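\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\AD}{AD}
\newcommand{\R}{\mathbb R}
\newcommand{\Mp}{\mathbb M^{n\times n}_+}
\newcommand{\E}{\mathcal E}
\newcommand{\sD}{\mathcal D}
\newcommand{\sS}{\mathcal S}
\newcommand{\sG}{\mathcal G}
\newcommand{\Om}{\Omega}
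\newcommand{\ue}{u_{\mathrm e}}
\newcommand{\pe}{p_{\mathrm e}}
\newcommand{\Fe}{F_{\mathrm e}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Unconditional Uniqueness in Elasticity]
{Unconditional Uniqueness of Equilibrium with Sufficiently Small Data in Finite Elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equilibrium of a homogeneous, hyperelastic body under dead loads is studied. It is shown that a smooth, strictly star-shaped body has exactly one classical equilibrium solution whenever the body force is small and the boundary displacement is close to an affine map. In contrast to the theorems of John and of Spector \& Spector, no bound is imposed on the strains of a competing solution. In contrast to the theorem of Knops \& Stuart, the data range over an open set. The solution is also the only local minimizer of the energy among Sobolev deformations. The material may be incompressible, or its energy may become infinite as the Jacobian tends to zero. The same conclusions are obtained for a class of mixed problems whose loaded boundary is in tension. For a neo-Hookean material the method gives an explicit uniqueness criterion, which is satisfied by the finite torsion of a cylinder up to a shear of $3/2$.
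\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the following question about a hyperelastic body $\overline\Om\subset\R^n$. If the loads and the boundary displacements are small, is there only one equilibrium solution? In Linear Elasticity the answer is Kirchhoff's uniqueness theorem. In Finite Elasticity, John~\cite{Jo72} proved that the displacement problem has at most one smooth solution \emph{among those whose strains are uniformly small}, and Spector \& Spector~\cite{SS19} extended his theorem to the mixed problem. These results are conditional. They restrict the unknown rather than the data, and so they do not prevent a lightly loaded body from having a second, highly strained, equilibrium. Our objective is to remove this restriction for star-shaped bodies.

Let $W:\Mp\to[0,\infty)$ be the stored-energy density, where $\Mp$ is the set of $n$ by $n$ matrices with positive determinant, and let $S:=\mathrm DW$ be the Piola-Kirchhoff stress. The displacement problem is
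\begin{equation}\label{eq:intro}
\Div S(\nabla u)+b=0\ \text{ in }\Om,\qquad u=d\ \text{ on }\partial\Om .
\end{equation}
We assume that $W$ is rank-one convex, is strongly quasiconvex at some $A\in\Mp$, and satisfies Ball's condition~\cite{Ba02}
\begin{equation}\label{eq:ball}
|F^{\mathrm T}S(F)|\le C\big(1+W(F)\big)\quad\text{for all }F\in\Mp .
\end{equation}
The usual compressible neo-Hookean and Mooney-Rivlin materials have these properties at every $A$. We prove, in Theorem~\ref{thm:small}:

\smallskip
\emph{If $\Om$ is smooth and strictly star-shaped, $d$ is close to $x\mapsto Ax$ in $C^{2,\alpha}$, and $b$ is small in $C^{0,\alpha}$, then \eqref{eq:intro} has exactly one classical solution. This solution minimizes the energy, and the energy has no other local minimizer in the Sobolev class of admissible deformations.}
\smallskip

This follows from a more general result, Theorem~\ref{thm:main}, which also applies to incompressible bodies and to certain mixed problems. Its hypotheses involve only one equilibrium solution, $\ue$. The deformed body $B=\ue(\Om)$ must be star-shaped, and the deformation gradient $\Fe=\nabla\ue\circ\ue^{-1}$ must satisfy
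\[
|\Fe(y)-A|+|(y\cdot\nabla)\Fe(y)|\le\delta\quad\text{for }y\in B.
\]
For the displacement problem $\delta$ does not depend on the body.

The proofs in \cite{Jo72,SS19} expand the energy about $\ue$ and control the remainder in BMO. Such an expansion gives no information about deformations with large strains. We instead compose an arbitrary deformation $u$ with $\ue^{-1}$ and shrink the result:
\begin{equation}\label{eq:alex}
v:=u\circ\ue^{-1},\qquad v_t(y):=t\,v(y/t),\qquad u_t:=v_t\circ\ue\qquad(0<t\le1),
\end{equation}
where $v$ is extended by the identity. We show that the total energy $\E$ satisfies
\begin{equation}\label{eq:decay}
\E(u_t)-\E(\ue)\le t^{\,n-1}\big[\E(u)-\E(\ue)\big],
\end{equation}
however far $u$ is from $\ue$. This excludes other local minimizers. The infinitesimal form of \eqref{eq:decay}, together with rank-one convexity at the boundary, excludes other classical solutions.

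It is important that we compose $u$ with $\ue^{-1}$ rather than subtract $\ue$ from it. Subtraction produces error terms that contain $S(\nabla u)$, and $|S|$ cannot be bounded by a multiple of $1+W$ if $W(F)\to\infty$ as $\det F\to0^+$. Composition produces $(\nabla u)^{\mathrm T}S(\nabla u)$, which \eqref{eq:ball} controls. It also preserves the constraints $\det\nabla u>0$ and $\det\nabla u=1$. For this reason the argument applies to incompressible bodies, a case left open in \cite{SS19}.

Several of these ingredients are borrowed. The path $v_t$ is Alexander's isotopy~\cite{Al23}, and its infinitesimal form is an identity of Pohozaev type~\cite{Po65}. For scalar semilinear equations with a small parameter, Schaaf~\cite{Sc00}, among others, obtained uniqueness by applying such an identity to the difference of two solutions. Reichel~\cite{Re04} has developed the general principle that an energy-decreasing group of transformations forces uniqueness. The choice of $\ue(\Om)$ as reference configuration follows \cite[Section~7]{SS19}.

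The closest earlier result is that of Knops \& Stuart~\cite{KS84}. They proved uniqueness among all smooth solutions on a star-shaped body when $b=0$ and $d$ is exactly affine, so that the solution is homogeneous. Taheri~\cite{Ta03} treated stationary points and strong local minimizers for the same data; see also Bevan~\cite{Be11} and Dancer \& Zhang~\cite{DZ00}. For other data, the results known to us concern either a restricted set of competitors \cite{GS79,Jo72,SS19,SS20} or absolute minimizers \cite{GNRT17,GKLP,SiS18,Zh91}. In particular, Zhang~\cite{Zh91} showed, for a class of polyconvex energies and small data, that Ball's minimizer~\cite{Ba77} is the solution given by the implicit function theorem. To our knowledge, uniqueness among all classical solutions has not previously been proved for an open set of data in three-dimensional Finite Elasticity with these materials.

Known examples of nonuniqueness show that some restrictions are unavoidable. An annulus that is clamped in its reference position can have infinitely many equilibria (Post \& Sivaloganathan~\cite{PS97}), so a geometric hypothesis is needed. There are also strongly quasiconvex, and even polyconvex, integrands whose Euler-Lagrange equations have highly irregular Lipschitz weak solutions (M\"uller \& \v Sver\'ak~\cite{MS03}, Sz\'ekelyhidi~\cite{Sz04}). We therefore require a competitor to be either a classical solution or a local minimizer.

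Some questions remain open. For the mixed problem we assume that the loaded part of the boundary is in tension, and we do not know whether this is necessary. We also do not know whether the bound on $(y\cdot\nabla)\Fe$ can be omitted. That bound may fail at an edge of the body, or where the two parts of the boundary meet. Finally, the method does not apply to the pure-traction problem.

In Section~\ref{sec:dil} we study the dilations \eqref{eq:alex} for a general integrand. In Section~\ref{sec:NLE} we give our constitutive assumptions and state Theorem~\ref{thm:main}, which is proved in Section~\ref{sec:CRC}. In Section~\ref{sec:small} we combine it with the implicit function theorem to obtain existence and uniqueness for small data. In Section~\ref{sec:NH} we consider large deformations of a neo-Hookean body.

\part*{Part I: Dilations in the Calculus of Variations}

\section{Integral Functionals on Star-Shaped Domains}\label{sec:dil}

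\subsection{Preliminaries}

Throughout, $n\ge2$, $H:L:=\tr(HL^{\mathrm T})$, $|H|^2:=H:H$, and $\|\cdot\|_{2,U}$ is the norm of $L^2(U)$. A set $X\subset\R^n$ is \emph{star-shaped} if $tX\subset X$ for all $t\in(0,1]$. In this section $B\subset\R^n$ is a bounded Lipschitz domain with outward unit normal $\nu$, the set $\Gamma\subset\partial B$ is nonempty and relatively open, and $\Sigma:=\partial B\setminus\Gamma$.

\begin{definition}\label{def:star}
The pair $(B,\Gamma)$ is \emph{star-shaped} if there is a closed, possibly empty, set $K\subset\R^n$ such that $K\cap B=\varnothing$, $K\cap\partial B=\Sigma$, and both $K$ and $K\cup B$ are star-shaped.
\end{definition}

\begin{remark}
There are three basic examples. (1).~$B$ is star-shaped, $\Gamma=\partial B$, and $K=\varnothing$. (2).~$B$ is a star-shaped region from which a closed, star-shaped cavity $K$ has been removed, and $\Gamma$ is the outer boundary. (3).~$B$ is smooth and strictly convex, $0\notin\overline B$, and $\Sigma$ is the closed part of $\partial B$ that is visible from the origin. Here $K$ is the union of the segments that join the origin to $\Sigma$.
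\end{remark}

\emph{For the rest of this section $(B,\Gamma)$ is star-shaped.} If $y\in\Gamma$, then $y\notin K\cup B$, and hence $sy\notin B$ for $s\ge1$. If $y\in\Sigma$, then $sy\in K$, and hence $sy\notin B$, for $0<s\le1$. Consequently
\begin{equation}\label{eq:signs}
y\cdot\nu\ge0\ \text{ a.e.\ on }\Gamma,\qquad y\cdot\nu\le0\ \text{ a.e.\ on }\Sigma .
\end{equation}

\begin{hypothesis}\label{hyp:f}
The integrand $f:\overline B\times\Mp\to\R$ satisfies:
\begin{enumerate}
\item $f$ and $\mathrm D_Gf$ are continuous, and $f\in C^1(B\times\Mp)$;
\item $f(y,I)=0$ for all $y\in\overline B$; and
\item $f(y,G)\ge0$ for all $y\in\Sigma$ and $G\in\Mp$.
\end{enumerate}
\end{hypothesis}

We write
\[
J(v):=\int_Bf\big(y,\nabla v(y)\big)\dd y,\qquad \dot f(y,G):=y\cdot\nabla_yf(y,G).
\]

\subsection{The Energy of a Dilated Mapping}

Let $1\le r<\infty$, and let $v\in W^{1,r}(B;\R^n)$ satisfy $v(y)=y$ on $\Gamma$. Set $w(y):=v(y)-y$ in $B$ and $w:=0$ outside $B$. Define
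\begin{equation}\label{eq:vt}
v_t(y):=y+t\,w(y/t)\quad(0<t\le1),\qquad v_0(y):=y .
\end{equation}

Put $O:=\R^n\setminus K$. Since $O\cap\partial B=\Gamma$, we have $w\in W^{1,r}(O;\R^n)$. By Definition~\ref{def:star}, the map $y\mapsto y/t$ sends $O$ into $O$ and $O\setminus B$ into $O\setminus B$. Thus $y\mapsto t\,w(y/t)$ lies in $W^{1,r}(O;\R^n)$ and vanishes on $O\setminus B$. It follows that $v_t\in W^{1,r}(B;\R^n)$, that $v_t(y)=y$ on $\Gamma$, and that, for a.e.\ $y\in B$,
\begin{equation}\label{eq:gradvt}
\nabla v_t(y)=\nabla v(y/t)\ \text{ if }y/t\in B,\qquad \nabla v_t(y)=I\ \text{ otherwise.}
\end{equation}
Dilations act continuously on $L^r(\R^n)$, and $\int_B|\nabla v_t-I|^r\dd y\le t^n\int_B|\nabla w|^r\dd y$. Hence $t\mapsto v_t$ is continuous from $[0,1]$ into $W^{1,r}(B;\R^n)$.

\begin{proposition}\label{prop:dil}
Let $f$ satisfy Hypothesis~\ref{hyp:f}. Suppose that $\sG\subset\Mp$, that $\Phi:\sG\to[0,\infty)$ is continuous, and that, for some constants $C,k>0$,
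\[
|f(y,G)|\le C\Phi(G),\qquad|\dot f(y,G)|\le k\Phi(G)\qquad(y\in B,\ G\in\sG).
\]
If $v$ is as above, $\nabla v\in\sG$ a.e., $\Phi(\nabla v)\in L^1(B)$, and $J(v)\ge k\int_B\Phi(\nabla v)\dd y$, then
\[
J(v_t)\le t^{\,n-1}J(v)\quad\text{for all }t\in[0,1].
\]
\end{proposition}

\begin{proof}
Fix $t\in(0,1)$ and let $B_t:=\{y\in B:ty\in B\}$. By \eqref{eq:gradvt} and $f(\cdot,I)=0$,
\begin{equation}\label{eq:Jt}
J(v_t)=t^n\int_{B_t}f\big(ty,\nabla v(y)\big)\dd y .
\end{equation}
Let $y\in B$ and $G\in\sG$, and put $g(y,G):=f(y,G)+k\log(1/t)\Phi(G)$. The segment from $ty$ to $y$ lies in $K\cup B$, and
\[
\Big|\frac{\mathrm d}{\mathrm ds}f(sy,G)\Big|\le\frac ks\,\Phi(G)\quad\text{whenever }sy\in B.
\]
If $y\in B_t$, then the segment does not meet $K$, because $K$ is star-shaped and $ty\notin K$. Therefore $f(ty,G)\le g(y,G)$. If $y\notin B_t$, let $s\in[t,1)$ be the largest number with $sy\notin B$. Then $sy\in K\cap\partial B=\Sigma$, and so $0\le f(sy,G)\le g(y,G)$. These two inequalities and \eqref{eq:Jt} give
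\[
t^{-n}J(v_t)\le\int_Bg(y,\nabla v)\dd y\le\big(1+\log(1/t)\big)J(v)\le t^{-1}J(v).\qedhere
\]
\end{proof}

\subsection{An Inequality for Solutions of the Euler-Lagrange Equations}

The derivative of $v_t$ at $t=1$ is $-z$, where
\[
z(y):=\nabla w(y)\,y-w(y).
\]
This field need not vanish on $\Gamma$, so it is not an admissible variation. However, as Knops \& Stuart~\cite{KS84} observed, rank-one convexity gives the resulting boundary term a sign. Here a function on $\Mp$ is \emph{rank-one convex} if it is convex on each segment whose endpoints lie in $\Mp$ and differ by a matrix of rank one. The determinant is affine on such a segment, which therefore lies in $\Mp$.

\begin{proposition}\label{prop:poh}
Let $f$ satisfy Hypothesis~\ref{hyp:f}, with $f(y,\cdot)$ rank-one convex for $y\in\Gamma$. Let $v\in C^2(B)\cap C^1(\overline B)$ satisfy $\det\nabla v>0$ on $\overline B$, $v(y)=y$ on $\Gamma$, and $\dot f(\cdot,\nabla v)\in L^1(B)$. Let $\pi\in C(\overline B)$, and suppose that either $\pi\equiv0$ or $\det\nabla v\equiv1$. Assume that
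\[
P:=\mathrm D_Gf(\cdot,\nabla v)-\pi\cof\nabla v
\]
is $C^1$ in $B$ and that, for some $\beta\in L^2(B;\R^n)$,
\[
\dv P+\beta=0\ \text{ in }B,\qquad P\nu=0\ \text{ a.e.\ on }\Sigma .
\]
Then, with $\rho:=\sup_{y\in B}|y|$,
\begin{equation}\label{eq:poh}
\int_B\big[nf(y,\nabla v)+\dot f(y,\nabla v)\big]\dd y\le2\rho\,\|\beta\|_{2,B}\|\nabla w\|_{2,B}.
\end{equation}
\end{proposition}

\begin{proof}
We have $\nabla z=(y\cdot\nabla)\nabla v$, and hence
\[
\pi\cof\nabla v:\nabla z=\pi\;y\cdot\nabla(\det\nabla v)=0 .
\]
Therefore the field $X:=f(y,\nabla v)\,y-P^{\mathrm T}z$, which belongs to $C^1(B)\cap C(\overline B)$, satisfies
\begin{equation}\label{eq:divX}
\dv X=nf+\dot f+\mathrm D_Gf:\nabla z-P:\nabla z+\beta\cdot z=nf+\dot f+\beta\cdot z .
\end{equation}

We claim that $X\cdot\nu\le0$ a.e.\ on $\partial B$. On $\Sigma$ we have $X\cdot\nu=(y\cdot\nu)f$, which is nonpositive by \eqref{eq:signs} and Hypothesis~\ref{hyp:f}(3). On $\Gamma$ we have $w=0$. Thus, at almost every point of $\Gamma$, $\nabla w=a\otimes\nu$ for some $a\in\R^n$, and $z=(y\cdot\nu)a$. If $\det\nabla v\equiv1$, then the affine function $s\mapsto\det(I+s\,a\otimes\nu)$ is constant, and so $\cof\nabla v:(a\otimes\nu)=0$. Hence, in both cases,
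\[
X\cdot\nu=(y\cdot\nu)\big[\psi(1)-\psi'(1)\big],\qquad\psi(s):=f(y,I+s\,a\otimes\nu).
\]
Since $\psi$ is convex on $[0,1]$, we have $\psi(1)-\psi'(1)\le\psi(0)=0$. The claim now follows from \eqref{eq:signs}.

By \eqref{eq:divX} and the divergence theorem, the left-hand side of \eqref{eq:poh} is at most $\|\beta\|_{2,B}\|z\|_{2,B}$. Finally, $(y\cdot\nu)|w|^2\le0$ a.e.\ on $\partial B$, so that
\[
n\int_B|w|^2\dd y\le-2\int_Bw\cdot(\nabla w\,y)\dd y .
\]
Thus $\|w\|_{2,B}\le\rho\|\nabla w\|_{2,B}$, and hence $\|z\|_{2,B}\le2\rho\|\nabla w\|_{2,B}$.
\end{proof}

\part*{Part II: Nonlinear Elasticity}

\section{Equilibrium Solutions and Their Uniqueness}\label{sec:NLE}

\subsection{The Constitutive Relation}

The body occupies the closure of a bounded Lipschitz domain $\Om\subset\R^n$ with outward unit normal $N$. We fix $A\in\Mp$ and $r\in[1,\infty)$, and we write $S:=\mathrm DW$ and $\mathbb A:=\mathrm D^2W(A)$.

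\begin{hypothesis}\label{hyp:W}
The stored-energy density $W\in C^4(\Mp;[0,\infty))$ satisfies:
\begin{enumerate}
\item $W$ obeys Ball's condition \eqref{eq:ball};
\item there is a $c>0$ such that
\[
\int_U\big[W(A+\nabla\varphi)-W(A)\big]\dd x\ge c\int_U|\nabla\varphi|^2\dd x
\]
for every bounded domain $U$ and every $\varphi\in W^{1,r}_0(U;\R^n)$ with $\det(A+\nabla\varphi)>0$ a.e.; and
\item $W$ is rank-one convex.
\end{enumerate}
\end{hypothesis}

For the mixed problem we shall also assume that $A=I$ is a natural state, in the sense that, for all $F\in\Mp$ and $Q\in\SO(n)$,
\begin{equation}\label{eq:natural}
W(QF)=W(F),\qquad W(I)=0,\qquad W(F)\ge c\dist^2\big(F,\SO(n)\big).
\end{equation}
We shall then use the following known consequence of Geometric Rigidity.

\begin{proposition}[{\cite[Theorem~3.1]{FJM02} and \cite[Section~3]{DNP02}}]\label{prop:GR}
Let $\sD\subset\partial\Om$ be nonempty and relatively open. There is a $C=C(\Om,\sD)$ such that every $\omega\in W^{1,2}(\Om;\R^n)$ that vanishes on $\sD$ satisfies
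\[
\|\nabla\omega\|_{2,\Om}\le C\,\big\|\dist\big(I+\nabla\omega,\SO(n)\big)\big\|_{2,\Om}.
\]
\end{proposition}

\begin{remark}\label{rem:examples}
(1).~Let $a_1>0$, $a_2\ge0$, $m_1\ge2$, and $m_2\ge1$. Let $h\ge0$ be smooth and convex on $(0,\infty)$, with $|sh'(s)|\le C(1+h(s))$; for example, $h(s)=s^2-\log s$. Then
\[
W(F)=a_1|F|^{m_1}+a_2|\cof F|^{m_2}+h(\det F)
\]
satisfies Hypothesis~\ref{hyp:W} at every $A\in\Mp$, with $r=n$. Indeed, (1) follows upon differentiating $L\mapsto W(FL)$ at $L=I$, and (3) follows from polyconvexity. For (2) one uses Jensen's inequality, the fact that minors are null Lagrangians, and
\[
|A+H|^m\ge|A|^m+\tfrac m2|A|^{m-2}\big(2A:H+|H|^2\big)\qquad(m\ge2).
\]
(2).~Proposition~\ref{prop:GR}, applied to a ball that contains $U$, shows that \eqref{eq:natural} implies Hypothesis~\ref{hyp:W}(2) with $A=I$ and $r=1$. The compressible neo-Hookean energy
\[
W(F)=\tfrac12(|F|^2-n)-\log\det F+\lambda(\det F-1)^2,\qquad\lambda\ge0,
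\]
satisfies both \eqref{eq:natural} and Hypothesis~\ref{hyp:W}.
\end{remark}

\subsection{Equilibrium Solutions and Local Minimizers}

Let $\sD\subset\partial\Om$ be nonempty and relatively open, and let $\sS:=\partial\Om\setminus\sD$. We are given a deformation $d$ of $\sD$, a body force $b\in L^\infty(\Om;\R^n)$, and a traction $s\in L^\infty(\sS;\R^n)$. We consider three problems, each with its own set $\sG$ of admissible gradients.
\begin{itemize}
\item The \emph{compressible displacement problem}: $\sD=\partial\Om$ and $\sG=\Mp$.
\item The \emph{incompressible displacement problem}: $\sD=\partial\Om$ and $A\in\sG=\SL(n)$.
\item The \emph{mixed problem}: $\sD\ne\partial\Om$, $\sG=\Mp$, $A=I$, and $W$ satisfies \eqref{eq:natural}.
\end{itemize}
The admissible deformations and their total energy are
\begin{gather*}
\AD:=\{u\in W^{1,r}(\Om;\R^n):\nabla u\in\sG\text{ a.e.},\ W(\nabla u)\in L^1(\Om),\ u=d\text{ on }\sD\},\\
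\E(u):=\int_\Om\big[W(\nabla u)-b\cdot u\big]\dd x-\int_\sS s\cdot u\dd\mathcal H^{n-1}.
\end{gather*}
A \emph{local minimizer} is a $u\in\AD$ that minimizes $\E$ on some $W^{1,r}$-neighborhood of $u$ in $\AD$.

A \emph{classical solution} is a $u\in\AD\cap\,C^2(\Om)\cap C^1(\overline\Om)$ with $\det\nabla u>0$ on $\overline\Om$ that satisfies
\begin{equation}\label{eq:EE}
\Div\big[S(\nabla u)-p\cof\nabla u\big]+b=0\ \text{ in }\Om,\qquad S(\nabla u)N=s\ \text{ a.e.\ on }\sS .
\end{equation}
For an incompressible body $p\in C^1(\Om)\cap C(\overline\Om)$ is an unknown pressure; otherwise $p:=0$. Our uniqueness statements refer to $u$, which determines the pressure up to a constant.

If a classical solution $\ue$ is one-to-one on $\overline\Om$, then it is a diffeomorphism onto the closure of a bounded Lipschitz domain (see \cite[Section~7]{SS19}). With $\pe$ its pressure, we then write
\begin{equation}\label{eq:notation}
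B:=\ue(\Om),\qquad\Gamma:=\ue(\sD),\qquad\Fe:=\nabla\ue\circ\ue^{-1},\qquad q:=\pe\circ\ue^{-1}.
\end{equation}

\subsection{The Uniqueness Theorem}

\begin{theorem}\label{thm:main}
Let $W$ satisfy Hypothesis~\ref{hyp:W}, and consider any one of the three problems above. There are constants $\delta>0$ and $M>0$ with the following property. Suppose that $\ue$ is a classical solution that is one-to-one on $\overline\Om$, and that
\begin{enumerate}
\item[(A)] the pair $(B,\Gamma)$ is star-shaped;
\item[(B)] $|\Fe-A|+|(y\cdot\nabla)\Fe|+|q|+|y\cdot\nabla q|\le\delta$ in $B$; and
\item[(C)] the Kirchhoff stress $S(\nabla\ue)(\nabla\ue)^{\mathrm T}$ is positive semidefinite on $\sS$.
\end{enumerate}
Then the following statements hold.
\begin{enumerate}
\item[(i)] Every $u\in\AD$ satisfies $\|\nabla u-\nabla\ue\|_{2,\Om}^2\le M\big[\E(u)-\E(\ue)\big]$.
\item[(ii)] For every $u\in\AD$ there is a path $u_t\in\AD$, $0\le t\le1$, continuous in $W^{1,r}$, that satisfies $u_0=\ue$, $u_1=u$, and \eqref{eq:decay}.
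\item[(iii)] If $u$ is any classical solution for the data $(d,\hat b,s)$, where $\hat b\in L^\infty(\Om;\R^n)$ is arbitrary, then
\[
\|\nabla u-\nabla\ue\|_{2,\Om}\le M\rho\,\|\hat b-b\|_{2,\Om},\qquad\rho:=\sup_{y\in B}|y| .
\]
\end{enumerate}
In particular, $\ue$ is the only classical solution and the only local minimizer for the data $(d,b,s)$. For the displacement problems, $\delta$ and $M$ depend only on $W$ and $A$. For the mixed problem they also depend on $\Om$ and $\sD$.
\end{theorem}

The proof is given at the end of the next section.

\begin{remark}
(1).~Hypothesis (C) is void for the displacement problems. The proof of (i) uses neither (A), (C), nor the derivatives in (B). Rank-one convexity is used only for (iii).

(2).~Suppose that $W(FQ)=W(F)$ for all $Q\in\SO(n)$. Then the function $R$ in \eqref{eq:R} below depends on $F$ only through $\sqrt{FF^{\mathrm T}}$. For the displacement problems the same proof therefore applies with $\Fe$ replaced in (B) by the left stretch tensor. In that case (B) is a condition on the strain and pressure of $\ue$ alone.

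(3).~Statement (iii) also covers live body forces $b(x,u)$, whether or not they are conservative. If $b$ is Lipschitz in $u$ with a sufficiently small constant, then (iii) and the Poincar\'e inequality again yield $u=\ue$.
\end{remark}

\section{Change of Reference Configuration; the Relative Energy}\label{sec:CRC}

\subsection{Pointwise Estimates}

For $F,G\in\Mp$ define the \emph{relative energy density}
\begin{equation}\label{eq:R}
R(F,G):=\frac{W(GF)-W(F)-S(F):(G-I)F}{\det F}.
\end{equation}
Then $R\in C^3$, $R(F,I)=0$, and $\mathrm D_GR(F,I)=0$. Since $W\ge0$, there is a $\kappa>0$ such that
\begin{equation}\label{eq:Phi}
\Phi(G):=R(A,G)+\kappa|G-I|^2\ge|G-I|^2\quad\text{for all }G\in\Mp .
\end{equation}
This follows from Taylor's theorem if $|G-I|\le\frac12$, and from $R(A,G)\ge-C(1+|G|)$ otherwise. Note that $|R(A,G)|\le(1+\kappa)\Phi(G)$.

Fix a closed ball $\mathcal N\subset\Mp$ centered at $A$. In this subsection $C$ denotes constants that depend only on $W$ and $A$. The next lemma is the key estimate; it holds for all $G$, including those with arbitrarily small determinant.

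\begin{lemma}\label{lem:key}
Let $W$ satisfy \eqref{eq:ball}. Then, for all $F\in\mathcal N$ and $G\in\Mp$,
\begin{gather}
C^{-1}\big(1+W(GA)\big)\le1+W(GF)\le C\big(1+W(GA)\big),\label{eq:comp}\\
|\mathrm D_FR(F,G)|\le C\Phi(G).\label{eq:key}
\end{gather}
Moreover, $|\tr(G-I)|\le C\Phi(G)$ whenever $\det G=1$.
\end{lemma}

\begin{proof}
The gradient of $F\mapsto W(GF)$ is
\[
G^{\mathrm T}S(GF)=F^{-\mathrm T}(GF)^{\mathrm T}S(GF).
\]
By \eqref{eq:ball} its norm is at most $C(1+W(GF))$. Thus $F\mapsto\log(1+W(GF))$ is Lipschitz on $\mathcal N$, uniformly in $G$, which gives \eqref{eq:comp}.

Suppose that $|G-I|\le\frac12$. The function $\mathrm D_FR$ is $C^2$, and both it and its derivative with respect to $G$ vanish at $G=I$. Taylor's theorem and compactness therefore give $|\mathrm D_FR(F,G)|\le C|G-I|^2\le C\Phi(G)$.

Suppose instead that $|G-I|\ge\frac12$. Differentiation of \eqref{eq:R}, together with the first paragraph of the proof, yields
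\[
|\mathrm D_FR(F,G)|\le C\big(1+|G|+W(GA)\big).
\]
Here $1+|G|\le C|G-I|^2$ and, by \eqref{eq:R}, $W(GA)\le C(|R(A,G)|+1+|G|)$. This proves \eqref{eq:key}.

Finally, if $\det G=1$ and $|G-I|\le1$, then the expansion of the determinant about $I$ shows that $|\tr(G-I)|\le C|G-I|^2$. For $|G-I|\ge1$ this inequality is clear.
\end{proof}

The next lemma will be applied on the loaded part of the boundary. Tension is used in a similar way in \cite{GNRT17,SS20}.

\begin{lemma}\label{lem:tension}
Let $A=I$, and let $W$ satisfy \eqref{eq:ball} and \eqref{eq:natural}. If $|F-I|$ is sufficiently small and $T:=S(F)F^{\mathrm T}$ is positive semidefinite, then $R(F,G)\ge0$ for all $G\in\Mp$.
\end{lemma}

\begin{proof}
By \eqref{eq:natural}, $T$ is symmetric and $S(I)=0$; in particular $|T|\le C|F-I|$. Let $G=QU$ be the polar decomposition of $G$. Then
\[
0\le T:(G-I)^{\mathrm T}(G-I)=T:(U-I)^2+2\,T:(U-G).
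\]
Since $W(GF)=W(UF)$, it follows that
\[
R(F,G)=R(F,U)+\frac{T:(U-G)}{\det F}\ge R(F,U)-C|F-I|\,|U-I|^2 .
\]
By \eqref{eq:key}, $R(F,U)\ge R(I,U)-C|F-I|\Phi(U)$. Also, $R(I,U)=W(U)\ge c|U-I|^2$, so that $\Phi(U)\le CW(U)$. Hence $R(F,G)\ge(1-C|F-I|)W(U)\ge0$.
\end{proof}

\subsection{The Energy and the Equilibrium Equations}

Let $\ue$ be a classical solution that is one-to-one on $\overline\Om$. With the notation \eqref{eq:notation}, define
\begin{equation}\label{eq:f}
f(y,G):=R\big(\Fe(y),G\big)+q(y)\tr(G-I).
\end{equation}
This integrand satisfies (1) and (2) of Hypothesis~\ref{hyp:f}, and it is rank-one convex in $G$ whenever $W$ is rank-one convex. For $u\in\AD$ put $v:=u\circ\ue^{-1}$ and $w(y):=v(y)-y$. Then $w\in W^{1,r}(B;\R^n)$, $w=0$ on $\Gamma$, and $\nabla v\in\sG$ a.e. At corresponding points $y=\ue(x)$,
\begin{equation}\label{eq:chain}
\nabla u=(\nabla v)\Fe,\qquad\nabla u-\nabla\ue=(\nabla w)\Fe .
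\end{equation}

\begin{lemma}\label{lem:change}
Every $u\in\AD$ satisfies $\E(u)-\E(\ue)=J(v)$. If $u$ is a classical solution for the data $(d,\hat b,s)$, with pressure $p$, then the field $P$ of Proposition~\ref{prop:poh} is $C^1$ in $B$ and satisfies the equations stated there, with
\[
\pi:=p\circ\ue^{-1},\qquad\beta:=\frac{(\hat b-b)\circ\ue^{-1}}{\det\Fe}.
\]
\end{lemma}

\begin{proof}
Let $S_{\mathrm e}:=S(\nabla\ue)-\pe\cof\nabla\ue$. We multiply the equilibrium equation for $\ue$ by $u-\ue$ and integrate by parts to find that
\[
\E(u)-\E(\ue)=\int_\Om\big[W(\nabla u)-W(\nabla\ue)-S_{\mathrm e}:(\nabla u-\nabla\ue)\big]\dd x .
\]
The first assertion follows from \eqref{eq:chain}, the identity $\cof F:HF=(\det F)\tr H$, and the change of variables $y=\ue(x)$.

Next, $Z:=S(\nabla u)-p\cof\nabla u-S_{\mathrm e}$ satisfies $\Div Z+\hat b-b=0$ in $\Om$ and $ZN=0$ a.e.\ on $\sS$. Its Piola transform is
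\[
\frac{Z\Fe^{\mathrm T}}{\det\Fe}=\frac{\big[S((\nabla v)\Fe)-S(\Fe)\big]\Fe^{\mathrm T}}{\det\Fe}+qI-\pi\cof\nabla v=P .
\]
The Piola identity gives $\dv P=(\Div Z)/\det\Fe=-\beta$. Since $\nu$ is parallel to $\Fe^{-\mathrm T}N$, we also have $P\nu=0$ a.e.\ on $\Sigma=\ue(\sS)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We take $\delta$ so small that (B) implies $\Fe\in\mathcal N$. In view of \eqref{eq:chain}, the norms $\|\nabla u-\nabla\ue\|_{2,\Om}$ and $\|\nabla w\|_{2,B}$ are then comparable, with constants that depend only on $A$.

We first show that there is a $c_1>0$, independent of $\ue$, such that every $u\in\AD$ satisfies
\begin{equation}\label{eq:coerc}
c_1\int_B|\nabla w|^2\dd y\le\int_BR(A,\nabla v)\dd y<\infty .
\end{equation}
The integral on the right is finite by \eqref{eq:comp}, because $W(\nabla u)\in L^1(\Om)$.

For the displacement problems $w\in W^{1,r}_0(B;\R^n)$, so the term in $R(A,\nabla v)$ that is linear in $\nabla w$ integrates to zero. Inequality \eqref{eq:coerc} then follows from Hypothesis~\ref{hyp:W}(2) with $U=A^{-1}B$ and $\varphi(x)=w(Ax)$.

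For the mixed problem $R(I,G)=W(G)\ge c\dist^2(G,\SO(n))$; in particular $\nabla w\in L^2$. By \eqref{eq:chain} and (B), $\omega:=u-\ue$ satisfies
\[
\dist\big(I+\nabla\omega,\SO(n)\big)\le\dist\big(\nabla v,\SO(n)\big)+\delta|\nabla w|
\]
at corresponding points. Proposition~\ref{prop:GR}, on the fixed domain $\Om$, therefore gives
\[
\|\nabla w\|_{2,B}\le C(\Om,\sD)\Big(\big\|\dist(\nabla v,\SO(n))\big\|_{2,B}+\delta\|\nabla w\|_{2,B}\Big).
\]
For small $\delta$ the last term can be absorbed, which proves \eqref{eq:coerc}.

Now define $k>0$ by $2k=(1+\kappa/c_1)^{-1}$. By \eqref{eq:Phi} and \eqref{eq:coerc}, $\Phi(\nabla v)\in L^1(B)$ and
\begin{equation}\label{eq:2k}
\int_BR(A,\nabla v)\dd y\ge2k\int_B\Phi(\nabla v)\dd y .
\end{equation}
Next,
\[
\dot f(y,G)=\mathrm D_FR(\Fe,G):(y\cdot\nabla)\Fe+(y\cdot\nabla q)\tr(G-I).
\]
Recall that $q\equiv0$ unless $\sG=\SL(n)$. Lemma~\ref{lem:key} and (B) thus yield
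\begin{equation}\label{eq:pert}
|f(y,G)-R(A,G)|+|\dot f(y,G)|\le C\delta\,\Phi(G)\le k\Phi(G)\qquad(y\in B,\ G\in\sG),
\end{equation}
once $\delta$ is sufficiently small. From \eqref{eq:2k}, \eqref{eq:pert}, and Lemma~\ref{lem:change} we obtain
\begin{equation}\label{eq:lower}
\E(u)-\E(\ue)=J(v)\ge k\int_B\Phi(\nabla v)\dd y\ge k\|\nabla w\|_{2,B}^2 ,
\end{equation}
which is (i).

After a further decrease of $\delta$, Lemma~\ref{lem:tension} and (C) show that $f$ satisfies Hypothesis~\ref{hyp:f}(3). Let $u_t:=v_t\circ\ue$, with $v_t$ given by \eqref{eq:vt}. By \eqref{eq:gradvt}, $\nabla v_t\in\sG$ a.e.\ and $W((\nabla v_t)A)\in L^1(B)$. Hence $u_t\in\AD$, by \eqref{eq:comp}. In view of (A), \eqref{eq:pert}, and \eqref{eq:lower}, Proposition~\ref{prop:dil} applies and gives (ii).

Let $u$ be as in (iii). By \eqref{eq:pert}, \eqref{eq:lower}, Lemma~\ref{lem:change}, and Proposition~\ref{prop:poh},
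\[
(n-1)k\|\nabla w\|_{2,B}^2\le(n-1)J(v)\le\int_B\big[nf+\dot f\,\big]\dd y\le2\rho\|\beta\|_{2,B}\|\nabla w\|_{2,B},
\]
and (iii) follows.

The choice $\hat b=b$ shows that $\ue$ is the only classical solution. By (i), $\ue$ is an absolute minimizer. Finally, if $u\in\AD$ and $u\ne\ue$, then $\E(u)>\E(\ue)$ by (i), and so $\E(u_t)<\E(u)$ for every $t<1$ by (ii). Thus $u$ is not a local minimizer. \qed

\section{Existence and Uniqueness for Small Data}\label{sec:small}

We now replace the hypotheses on $\ue$ by hypotheses on the data. Fix $\alpha\in(0,1)$. We call a bounded $C^1$ domain \emph{strictly star-shaped} if $x\cdot N>0$ on its boundary. The vector field $-x$ then points into the domain at each boundary point, so the domain and its closure are star-shaped.

\subsection{The Displacement Problem}

\begin{theorem}\label{thm:small}
Let $W$ satisfy Hypothesis~\ref{hyp:W}, and let $\Om$ be strictly star-shaped and of class $C^{2,\alpha}$. There is an $\varepsilon>0$ such that, whenever
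\[
\|d-Ax\|_{C^{2,\alpha}(\overline\Om)}+\|b\|_{C^{0,\alpha}(\overline\Om)}<\varepsilon,
\]
the compressible displacement problem has exactly one classical solution. This solution is a $C^{2,\alpha}$ diffeomorphism, it minimizes $\E$ on $\AD$, and it is the only local minimizer. The same is true of the incompressible displacement problem, provided that $\int_\Om\det\nabla d\dd x=|\Om|$.
\end{theorem}

\begin{proof}
The existence of a solution near $Ax$ is classical (see \cite{Ci88,Va88} and, for incompressible bodies, \cite{LD85}); we recall the argument. Let $\mathcal X$ consist of those $\varphi\in C^{2,\alpha}(\overline\Om;\R^n)$ that vanish on $\partial\Om$. Since $W\in C^4$, the map
\[
(\varphi,d,b)\mapsto\Div S(\nabla d+\nabla\varphi)+b\in C^{0,\alpha}
\]
is $C^1$ near $(0,Ax,0)$, where it vanishes. Its derivative with respect to $\varphi\in\mathcal X$ at that point is $\varphi\mapsto\Div\mathbb A[\nabla\varphi]$. Hypothesis~\ref{hyp:W}(2), applied to small multiples of test functions, shows that
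\[
\int_\Om\nabla\varphi:\mathbb A[\nabla\varphi]\dd x\ge2c\int_\Om|\nabla\varphi|^2\dd x\quad\text{for all }\varphi\in W^{1,2}_0(\Om;\R^n).
\]
By the Lax-Milgram lemma and the Schauder theory of \cite{ADN64}, the derivative is an isomorphism from $\mathcal X$ onto $C^{0,\alpha}$.

For an incompressible body, let $\mathcal Y$ be the space of functions in $C^{1,\alpha}(\overline\Om)$ with mean zero. With $u=d+\varphi$ and $p\in\mathcal Y$, we use instead the map whose value is
\[
\Big(\Div\big[S(\nabla u)-p\cof\nabla u\big]+b,\ \ \det\nabla u-\frac1{|\Om|}\int_\Om\det\nabla u\dd x\Big)\in C^{0,\alpha}\times\mathcal Y .
\]
Since $\int_\Om\det\nabla u\dd x=\int_\Om\det\nabla d\dd x$, its zeros satisfy $\det\nabla u=1$ when $d$ obeys the stated volume condition. Its derivative with respect to $(\varphi,p)$ is
\[
(\varphi,p)\mapsto\big(\Div(\mathbb A[\nabla\varphi]-p\cof A),\ \cof A:\nabla\varphi\big).
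\]
In the variable $Ax$ this is a Stokes system with a constant, coercive principal part. It too is an isomorphism, by the Lax-Milgram lemma, the solvability of the divergence equation, and \cite{ADN64}.

In either case the implicit function theorem gives a classical solution with $(\ue,\pe)\to(Ax,0)$ in $C^{2,\alpha}\times C^{1,\alpha}$ as $\varepsilon\to0$. For small $\varepsilon$, $\ue-Ax$ has an extension to $\R^n$ with small $C^1$ norm. Thus $\ue$ is one-to-one on $\overline\Om$, and it satisfies (B) of Theorem~\ref{thm:main}. On $\partial B$, the quantity $y\cdot\nu$ is a positive multiple of $(\nabla\ue)^{-1}\ue\cdot N$, which is uniformly close to $x\cdot N>0$. Hence (A) holds as well, and Theorem~\ref{thm:main} completes the proof.
\end{proof}

At arbitrary strains we obtain uniqueness on small parts of the body.

\begin{corollary}
Let $W$ satisfy Hypothesis~\ref{hyp:W} at every $A\in\sG$. Let $\ue$ be any classical solution, and let $x_0\in\Om$. Then, on each sufficiently small ball centered at $x_0$, $\ue$ is the only classical solution, and the only local minimizer, of the displacement problem with its own boundary values and body force.
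\end{corollary}

\begin{proof}
We may add constants to $\ue$ and $\pe$ so that both vanish at $x_0$. Take $A=\nabla\ue(x_0)$. On a ball of small radius $\ell$, the map $\ue$ is one-to-one and the left-hand side of (B) is $O(\ell)$. The image is strictly star-shaped, because $(\nabla\ue)^{-1}\ue\cdot N=\ell+O(\ell^2)$ on the sphere. Since $\delta$ does not depend on the domain, Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{The Mixed Problem for a Thick Shell}

\begin{theorem}\label{thm:shell}
Let $W$ satisfy \eqref{eq:natural} and Hypothesis~\ref{hyp:W} with $A=I$. Let $\Om_0$ and $\Om_1$ be strictly star-shaped domains of class $C^{2,\alpha}$ with $\overline{\Om}_0\subset\Om_1$. Set $\Om=\Om_1\setminus\overline\Om_0$, $\sD=\partial\Om_1$, and $\sS=\partial\Om_0$. If $(d-x,b,s)$ is sufficiently small in $C^{2,\alpha}\times C^{0,\alpha}\times C^{1,\alpha}$, then the implicit function theorem yields a classical solution $\ue$ near the identity. If its Kirchhoff stress is positive semidefinite on $\sS$, then $\ue$ is the only classical solution and the only local minimizer.
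\end{theorem}

\begin{proof}
By \eqref{eq:natural} and Korn's inequality, the linearized mixed problem is coercive. Since $\sD$ and $\sS$ are disjoint and closed, the Schauder theory of \cite{ADN64} applies. As in the proof of Theorem~\ref{thm:small}, we obtain a solution $\ue$ that satisfies (B) and that extends to a diffeomorphism of $\R^n$ for which $\ue(\Om_0)$ and $\ue(\Om_1)$ are strictly star-shaped. Then (A) holds with $K=\ue(\overline\Om_0)$, and the result follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
The tension hypothesis can be checked in the linear theory. Take $s=0$, $d=x+\varepsilon d_1$, and $b=\varepsilon b_1$, and let $u_1$ solve the linearized problem with data $(d_1,b_1,0)$. The Kirchhoff stress of $\ue$ is $\varepsilon\mathbb A[\nabla u_1]+o(\varepsilon)$, and it annihilates the normal to the deformed cavity. It is therefore positive semidefinite on $\sS$, for small $\varepsilon>0$, whenever $\mathbb A[\nabla u_1]$ is positive definite on the tangent spaces of $\sS$. This condition is open in $(d_1,b_1)$. It holds for an isotropic spherical shell whose outer surface is pulled radially outward.
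\end{remark}

\section{Large Deformations of a Neo-Hookean Body}\label{sec:NH}

For a specific material Proposition~\ref{prop:poh} can be used without a smallness assumption. In this section we consider the incompressible displacement problem with $W(F)=\frac12|F|^2$. We treat the pressure by a convexity argument that Ghoussoub, Kim, Lavenant, \& Palmer~\cite{GKLP} used in their study of absolute minimizers.

\begin{theorem}\label{thm:NH}
Let $\ue$ be a classical solution that is one-to-one on $\overline\Om$. Suppose that $B$ is convex, $0\in B$, $L:=\Fe\Fe^{\mathrm T}\in C^1(\overline B)$, and $q\in C^3(\overline B)$. Define
\[
L^*:=nL+(y\cdot\nabla)L,\qquad q^*:=nq+y\cdot\nabla q .
\]
Assume that there is a $\lambda\in\R$ such that $\nabla^2q^*\ge-\lambda I$ in $B$ and
\begin{equation}\label{eq:NH}
\int_B\nabla w:(\nabla w)L^*\dd y>\lambda\int_B|w|^2\dd y\quad\text{for all nonzero }w\in W^{1,2}_0(B;\R^n).
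\end{equation}
Then $\ue$ is the only classical solution.
\end{theorem}

\begin{proof}
Here \eqref{eq:f} reduces to $f(y,I+H)=\frac12H:HL+q\tr H$. If $u$ is a classical solution, then Lemma~\ref{lem:change} and Proposition~\ref{prop:poh}, with $\beta=0$, give
\begin{equation}\label{eq:NH2}
\int_B\big[\tfrac12\nabla w:(\nabla w)L^*+q^*\dv w\big]\dd y\le0 .
\end{equation}
The map $v$ is the identity on $\partial B$, and $\det\nabla v=1$. By degree theory, each point of $B$ has exactly one preimage in $B$, and no point outside $\overline B$ has any. Thus $v(B)\subset\overline B$ and, by the area formula, $\int_Bq^*(v)\dd y=\int_Bq^*\dd y$. An integration by parts and Taylor's theorem on the convex set $\overline B$ now yield
\[
\int_Bq^*\dv w\dd y=\int_B\big[q^*(y+w)-q^*(y)-\nabla q^*(y)\cdot w\big]\dd y\ge-\frac\lambda2\int_B|w|^2\dd y .
\]
Together with \eqref{eq:NH} and \eqref{eq:NH2}, this forces $w=0$.
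\end{proof}

We apply this criterion to Rivlin's torsion of a cylinder~\cite{Ri48}. The length of the cylinder, and hence the total angle of twist, is arbitrary.

\begin{corollary}
Let $n=3$, $b=0$, and $\Om=\{x:x_1^2+x_2^2<a^2,\ |x_3|<\ell\}$. Let $\ue(x)=Q(\tau x_3)x$, where $Q(\theta)$ is the rotation by the angle $\theta$ about $e_3$. If $|\tau|a\le\frac32$, then $\ue$ is the only classical solution that agrees with $\ue$ on $\partial\Om$.
\end{corollary}

\begin{proof}
Here $B=\Om$. Write $y'=(y_1,y_2,0)$ and $\xi(y):=\tau e_3\times y$. Then $\Fe=(I+\xi\otimes e_3)Q(\tau y_3)$, so that
\[
L=I+\xi\otimes e_3+e_3\otimes\xi+\xi\otimes\xi,\qquad\dv L=-\tau^2y' .
\]
The equilibrium equation $\dv(L-qI)=0$ therefore holds with $q=-\frac12\tau^2|y'|^2$. Since $\xi$ is linear in $y$,
\[
L^*=3I+4(\xi\otimes e_3+e_3\otimes\xi)+5\,\xi\otimes\xi,\qquad q^*=-\tfrac52\tau^2|y'|^2 .
\]
Thus we may take $\lambda=5\tau^2\le45/(4a^2)$. For $g\in\R^3$ we have, since $|\xi|\le\frac32$,
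\[
g\cdot L^*g=3|g'|^2+3\big(g_3+\tfrac43\,\xi\cdot g'\big)^2-\tfrac13(\xi\cdot g')^2\ge\tfrac94|g'|^2 .
\]
The first Dirichlet eigenvalue of a disk of radius $a$ is $j^2/a^2$, where $j>2.4$ is the first zero of the Bessel function $J_0$. We apply the last inequality to each row of $\nabla w$, and the Poincar\'e inequality on each cross-section, to obtain
\[
\int_B\nabla w:(\nabla w)L^*\dd y\ge\frac{9j^2}{4a^2}\int_B|w|^2\dd y .
\]
Since $j^2>5$, this gives \eqref{eq:NH}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN64} Agmon, S., Douglis, A., Nirenberg, L.: Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II. Commun. Pure Appl. Math. \textbf{17}, 35--92 (1964)

\bibitem{Al23} Alexander, J. W.: On the deformation of an $n$-cell. Proc. Nat. Acad. Sci. USA \textbf{9}, 406--407 (1923)

\bibitem{Ba77} Ball, J. M.: Convexity conditions and existence theorems in nonlinear elasticity. Arch. Ration. Mech. Anal. \textbf{63}, 337--403 (1977)

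\bibitem{Ba02} Ball, J. M.: Some open problems in elasticity. In: Geometry, Mechanics, and Dynamics, pp. 3--59. Springer, New York (2002)

\bibitem{Be11} Bevan, J. J.: Extending the Knops-Stuart-Taheri technique to $C^1$ weak local minimizers in nonlinear elasticity. Proc. Amer. Math. Soc. \textbf{139}, 1667--1679 (2011)

\bibitem{Ci88} Ciarlet, P. G.: Mathematical Elasticity, vol. I. Elsevier, Amsterdam (1988)

\bibitem{DNP02} Dal Maso, G., Negri, M., Percivale, D.: Linearized elasticity as $\Gamma$-limit of finite elasticity. Set-Valued Anal. \textbf{10}, 165--183 (2002)

\bibitem{DZ00} Dancer, E. N., Zhang, K.: Uniqueness of solutions for some elliptic equations and systems in nearly star-shaped domains. Nonlinear Anal. \textbf{41}, 745--761 (2000)

\bibitem{FJM02} Friesecke, G., James, R. D., M\"uller, S.: A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity. Commun. Pure Appl. Math. \textbf{55}, 1461--1506 (2002)

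\bibitem{GNRT17} Gao, D., Neff, P., Roventa, I., Thiel, C.: On the convexity of nonlinear elastic energies in the right Cauchy-Green tensor. J. Elast. \textbf{127}, 303--308 (2017)

\bibitem{GKLP} Ghoussoub, N., Kim, Y.-H., Lavenant, H., Palmer, A. Z.: Hidden convexity in a problem of nonlinear elasticity. arXiv:2004.10287 (2020)

\bibitem{GS79} Gurtin, M. E., Spector, S. J.: On stability and uniqueness in finite elasticity. Arch. Ration. Mech. Anal. \textbf{70}, 153--165 (1979)

\bibitem{Jo72} John, F.: Uniqueness of non-linear elastic equilibrium for prescribed boundary displacements and sufficiently small strains. Commun. Pure Appl. Math. \textbf{25}, 617--634 (1972)

\bibitem{KS84} Knops, R. J., Stuart, C. A.: Quasiconvexity and uniqueness of equilibrium solutions in nonlinear elasticity. Arch. Ration. Mech. Anal. \textbf{86}, 233--249 (1984)

\bibitem{LD85} Le Dret, H.: Constitutive laws and existence questions in incompressible nonlinear elasticity. J. Elast. \textbf{15}, 369--387 (1985)

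\bibitem{MS03} M\"uller, S., \v Sver\'ak, V.: Convex integration for Lipschitz mappings and counterexamples to regularity. Ann. of Math. \textbf{157}, 715--742 (2003)

\bibitem{Po65} Pohozaev, S. I.: On the eigenfunctions of the equation $\Delta u+\lambda f(u)=0$. Dokl. Akad. Nauk SSSR \textbf{165}, 36--39 (1965)

\bibitem{PS97} Post, K. D. E., Sivaloganathan, J.: On homotopy conditions and the existence of multiple equilibria in finite elasticity. Proc. Roy. Soc. Edinburgh Sect. A \textbf{127}, 595--614 (1997)

\bibitem{Re04} Reichel, W.: Uniqueness Theorems for Variational Problems by the Method of Transformation Groups. Lecture Notes in Math. 1841. Springer, Berlin (2004)

\bibitem{Ri48} Rivlin, R. S.: Large elastic deformations of isotropic materials. III. Philos. Trans. Roy. Soc. London Ser. A \textbf{240}, 509--525 (1948)

\bibitem{Sc00} Schaaf, R.: Uniqueness for semilinear elliptic problems: supercritical growth and domain geometry. Adv. Differential Equations \textbf{5}, 1201--1220 (2000)

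\bibitem{SiS18} Sivaloganathan, J., Spector, S. J.: On the uniqueness of energy minimizers in finite elasticity. J. Elast. \textbf{133}, 73--103 (2018)

\bibitem{SS19} Spector, D. E., Spector, S. J.: Uniqueness of equilibrium with sufficiently small strains in finite elasticity. Arch. Ration. Mech. Anal. \textbf{233}, 409--449 (2019); arXiv:1804.06971

\bibitem{SS20} Spector, D. E., Spector, S. J.: BMO and elasticity: Korn's inequality; local uniqueness in tension. arXiv:2004.02368 (2020)

\bibitem{Sz04} Sz\'ekelyhidi, L., Jr.: The regularity of critical points of polyconvex functionals. Arch. Ration. Mech. Anal. \textbf{172}, 133--152 (2004)

\bibitem{Ta03} Taheri, A.: Quasiconvexity and uniqueness of stationary points in the multi-dimensional calculus of variations. Proc. Amer. Math. Soc. \textbf{131}, 3101--3107 (2003)

\bibitem{Va88} Valent, T.: Boundary Value Problems of Finite Elasticity. Springer, New York (1988)

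\bibitem{Zh91} Zhang, K.: Energy minimizers in nonlinear elastostatics and the implicit function theorem. Arch. Ration. Mech. Anal. \textbf{114}, 95--117 (1991)

\end{thebibliography}
\end{document}
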